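\documentclass{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\renewcommand{\Re}{\mathop{\rm Re}\nolimits}
\renewcommand{\Im}{\mathop{\rm Im}\nolimits}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{{\mathbb R}}
\newcommand{\im}{{\rm i}}
\newcommand{\A}{{\mathcal A}}
\newcommand{\T}{{\mathcal T}}
\newcommand{\NN}{{\mathcal N}}
\numberwithin{equation}{section}

\begin{document}
\title{On the asymptotic velocities of bounded solutions of the NLS with a potential}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the distribution of $x/t$ converges for every $H^1$ bounded solution of an energy subcritical NLS, with or without a decaying potential, in any dimension. There are no smallness, symmetry or spectral hypotheses, and no Fermi Golden Rule. If $d\ge3$, the potential is short range and the nonlinearity is at least mass critical at the origin, the solution splits into a free wave and finitely many clusters moving along straight rays. In all cases the weak limits of translates of the solution do not radiate in either time direction. The proofs rest on the almost convexity of a potential of the mass density, which we obtain by sup-convolution.
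\end{abstract}

\section{Introduction}

Our subject is the large time behavior, for data of arbitrary size, of
\begin{equation}\label{NLS}
\im u_t=-\Delta u+V(x)u+\beta(|u|^2)u,\qquad u(0)=u_0,\qquad x\in\R^d,\quad d\ge1.
\end{equation}
Three hypotheses are in force throughout. The case $V=0$ is included.
\begin{itemize}
\item[(H1)] $V\in C^1(\R^d,\R)$ and $|V(x)|+\langle x\rangle|\nabla V(x)|\le C\langle x\rangle^{-\eta}$ for some $\eta\in(0,1]$.
\item[(H2)] $\beta\in C^0([0,\infty),\R)\cap C^1((0,\infty),\R)$, and there are $1<p\le q<\infty$, with $q<\frac{d+2}{d-2}$ if $d\ge3$, such that
\[
|\beta(s^2)|+s^2|\beta'(s^2)|\le C(s^{p-1}+s^{q-1})\quad\text{for }s>0 .
\]
\item[(H3)] $u\in C^0([0,\infty),H^1)$ solves \eqref{NLS} and $\sup_{t\ge0}\|u(t)\|_{H^1}\le E<\infty$.
\end{itemize}
For focusing mass subcritical powers, (H3) holds for every $u_0\in H^1$.

According to the soliton resolution conjecture, such a $u$ should break up into radiation and solitary waves, each with a limiting velocity. One part of this prediction concerns the way the mass spreads out in space. The other concerns the shape of the pieces that do not disperse. We prove the first part and reduce the second, in the norms $L^r$ with $r>2$, to a Liouville problem.

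\subsection{Statement of the main results}

For $t\neq0$ let $\mu_t$ be the distribution of $x/t$, that is
\[
\int\varphi\,d\mu_t=\int\varphi(x/t)|u(t,x)|^2dx .
\]
Convergence of measures is always tested against bounded continuous functions.

\begin{theorem}\label{th:vel}
Assume {\rm(H1)--(H3)}. Then $\mu_t$ converges, as $t\to+\infty$, to a measure $\mu_+$ on $\R^d$ with total mass $\|u_0\|^2_{L^2}$.
\end{theorem}

To describe $\mu_+$ we add a hypothesis which rules out solitons of arbitrarily small mass and bounded $H^1$ norm far from the potential.
\begin{itemize}
\item[(H4)] $d\ge3$, $p\ge1+4/d$ and $|V(x)|\le C\langle x\rangle^{-1-\eta}$.
\end{itemize}
Fix $\chi_0\in C_c^\infty(\{|x|<2\},[0,1])$ equal to $1$ on the unit ball. We denote by $\widehat h$ the unitary Fourier transform of $h$.

\begin{theorem}\label{th:scatt}
Assume {\rm(H1)--(H4)}. There exist $h_+\in H^1$, an integer $N\ge0$, distinct $v_1,\dots,v_N\in\R^d$, masses $m_j>0$ and a function $\delta(t)\to0$ such that, for
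\[
u_j(t,x):=\chi_0\Big(\frac{x-v_jt}{t\delta(t)}\Big)u(t,x),
\]
we have $\|u_j(t)\|_{L^2}^2\to m_j$ and
\begin{equation}\label{eq:dec}
\lim_{t\to+\infty}\Big\|u(t)-e^{\im t\Delta}h_+-\sum_{j=1}^Nu_j(t)\Big\|_{H^\sigma}=0\quad\text{for all }0\le\sigma<1 .
\end{equation}
Moreover
\begin{equation}\label{eq:mu}
\mu_+=2^{-d}|\widehat h_+(y/2)|^2dy+\sum_{j=1}^Nm_j\delta_{v_j}.
\end{equation}
There is $m_*=m_*(d,\beta,E)>0$ such that $m_j\ge m_*$, except possibly when $v_j=0$ and $V\not\equiv0$.
\end{theorem}

The third result looks inside the clusters and does not need (H4). We call a solution $U\in C^0(\R,H^1)\cap L^\infty(\R,H^1)$ \emph{non-radiating with velocity} $v$ if its distribution of $x/t$ converges to $\|U(0)\|^2_{L^2}\delta_v$ both as $t\to+\infty$ and as $t\to-\infty$.

\begin{theorem}\label{th:prof}
Assume {\rm(H1)--(H3)}. Let $t_n\to+\infty$, let either $x_n\equiv0$ or $|x_n|\to\infty$, and suppose that $u(t_n,\cdot+x_n)\rightharpoonup U_0\ne0$ in $H^1$. Let $U$ be the solution with $U(0)=U_0$ of \eqref{NLS} in the first case, and of \eqref{NLS} with $V=0$ in the second.

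Then $x_n/t_n$ converges to a point $v$ with $\mu_+(\{v\})\ge\|U_0\|_{L^2}^2$, and $U$ is global and non-radiating with velocity $v$. Furthermore, for some $\alpha=\alpha(d,p,q,\eta)>0$,
\begin{equation}\label{eq:loc}
\lim_{|t|\to\infty}\int_{|x-vt|>|t|^{1-\alpha/2}}|U(t,x)|^2dx=0 .
\end{equation}
\end{theorem}

\begin{corollary}\label{cor}
Assume {\rm(H1)--(H3)}. Every sequence $t_n\to+\infty$ has a subsequence for which there are at most countably many non-radiating solutions $U_k$, and centers $x_{k,n}$, such that
\[
\lim_{K\to\infty}\limsup_{n\to\infty}\Big\|u(t_n)-\sum_{k\le K}U_k(0,\cdot-x_{k,n})\Big\|_{L^r}=0
\]
for all $r>2$ with $(d-2)r<2d$. The velocity of $U_k$ is $\lim_n x_{k,n}/t_n$ and is an atom of $\mu_+$. Under {\rm(H4)} there are at most $1+\|u_0\|_{L^2}^2/m_*$ profiles.
\end{corollary}

\begin{remark}
Suppose that for all large $t$ a fixed fraction, larger than $1/2$, of the mass lies within a fixed distance of a point $y(t)$. Each limit point of $y(t)/t$ is then an atom of $\mu_+$ carrying more than half of the mass, so $y(t)/t$ converges. In particular, a soliton which remains orbitally stable has an asymptotic velocity, whatever the spectrum of its linearization.
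\end{remark}

\begin{remark}
We do not prove that the $U_k$ are solitons, and we do not prove \eqref{eq:dec} for $\sigma=1$. The first statement is false under (H1)--(H3) alone, because the 1D cubic NLS has breathers \cite{SY}. Multi-solitons \cite{MM} show that $\mu_+$ can have any finite number of atoms. A cluster need not stay at bounded distance from its ray, since two solitons can separate at a logarithmic rate \cite{Ng}.
\end{remark}

Our starting point is the theorem of Cuccagna and Maeda \cite{CM1}. They take $d=3$, a Schwartz potential and a smooth $\beta$, so that (H1), (H2) and (H4) hold with $p=3$. For data near a ground state which interacts weakly with $V$, and under spectral hypotheses and a Fermi Golden Rule, they obtain a limiting velocity and a free wave $h_+$. They also identify what remains as a ground state, with convergence in $H^1$. See \cite{CM2} for potentials with a bound state, \cite{Pe,RSS} for several solitons and \cite{CM3} for a survey. All this work is perturbative. Theorems \ref{th:vel} and \ref{th:scatt} show that limiting velocities and scattering need none of those hypotheses, and that they survive strong interactions and any number of collisions.

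For large data the closest results are due to Tao. In \cite{T1} he splits bounded radial solutions of the 3D cubic NLS into a free wave and a weakly bound part. In \cite{T2}, for $d\ge5$ and mass supercritical nonlinearities, he shows without symmetry that the bound part is a sum of boundedly many translates of functions in a compact subset of $H^1$. The motion of the centers is left undetermined there. Liu and Soffer \cite{LS} treat general interactions in the radial case, and Soffer and Wu \cite{SW} construct the free channel for general data. Hassell, Jia and Wu \cite{HJW} study scattering in space-time cones and formulate a weak soliton resolution conjecture. Theorem \ref{th:scatt} is a result in that direction. To our knowledge, the existence of asymptotic velocities for general non radial solutions was not known for any non integrable focusing NLS.

The model for Theorem \ref{th:vel} is the $N$-body problem, see Marchal and Saari \cite{MS}, Graf \cite{Gr} and Derezi\'nski \cite{De}. In \cite{Gr,De} one uses a convex weight which is flat in the directions in which the forces act. For the NLS the obstruction to convexity is the negative pressure inside the lumps of the solution. Their number and positions are unknown, and in the mass subcritical case there are lumps of every small mass. So the weight cannot be chosen in advance.

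We let the solution choose it. After projection on a line, as in \cite{PV}, mass, current and stress form the Hessian of one function $F(t,s)$. The same tensor, when it is positive, is the object of \cite{Se}. Here it is not positive. However, the sup-convolution of $F$ in $s$, a device from the theory of viscosity solutions \cite{Je}, only sees points of low density, and there the pressure is negligible. As a result $F$ is convex up to a sublinear error, see Proposition \ref{prop:convex}. This gives Theorem \ref{th:vel} in Sect. \ref{sec:vel} and Theorem \ref{th:prof} in Sect. \ref{sec:prof}. Once $\mu_+$ is known to exist, a weight of Graf's type can be fitted to its large atoms. In Sect. \ref{sec:disp}--\ref{sec:end} we combine it with the endpoint Strichartz estimate \cite{KT} and with a phase space splitting in the spirit of Enss \cite{En}.

\section{Set up}

We write $\langle x\rangle=(1+|x|^2)^{1/2}$ and $a_\pm=\max(\pm a,0)$. Outside Sect. \ref{sec:disp}--\ref{sec:end}, implicit constants depend only on $d,V,\beta,E$. Equation \eqref{NLS} is locally well posed in $H^1$, with uniqueness in $L^\infty_tH^1_x$, see \cite[Ch. 4]{Ca}.

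\subsection{The local conservation laws}

The pressure is $P(s)=s\beta(s)-\int_0^s\beta$. By (H2),
\begin{equation}\label{eq:P}
|P(|z|^2)|+|z|\,|\nabla_zP(|z|^2)|\lesssim|z|^{p+1}+|z|^{q+1}.
\end{equation}
We use two standard identities for $H^1$ solutions. If $a(x)$ is bounded and Lipschitz,
\begin{equation}\label{eq:mass}
\frac d{dt}\int a|u|^2=2\int\nabla a\cdot\Im(\bar u\nabla u).
\end{equation}
If $a(t,x)$ is real and smooth, with bounded derivatives of all orders $\ge1$, then $M_a:=\int\big(a_t|u|^2+2\nabla a\cdot\Im(\bar u\nabla u)\big)$ satisfies
\begin{equation}\label{eq:mom}
\begin{aligned}
\dot M_a=\int\Big[&a_{tt}|u|^2+4\nabla a_t\cdot\Im(\bar u\nabla u)+4\Re\nabla^2a(\nabla u,\nabla\bar u)\\
&+2\Delta a\,P(|u|^2)-\Delta^2a\,|u|^2-2\nabla a\cdot\nabla V|u|^2\Big]dx .
\end{aligned}
\end{equation}
Taking $a=(1-\chi_0(x/R))^2$ in \eqref{eq:mass} we get
\begin{equation}\label{eq:tight}
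\|u(t)\|_{L^2(|x|>2R)}\le\|u_0\|_{L^2(|x|>R)}+Ct/R .
\end{equation}
In particular the family $(\mu_t)_{t\ge1}$ is tight.

\subsection{The mass potential}

Fix a unit vector $\theta$ and set $x_\theta=\theta\cdot x$, $\partial_\theta=\theta\cdot\nabla$. By \eqref{eq:mass} there is a unique $F=F^\theta\in C^1([0,\infty)\times\R)$ with $F(0,0)=0$ and
\begin{equation}\label{eq:F}
F_s(t,s)=-\int_{x_\theta>s}|u(t)|^2dx,\qquad F_t(t,s)=2\int_{x_\theta>s}\Im(\bar u\,\partial_\theta u)(t)\,dx .
\end{equation}
The function $F$ is convex in $s$, and $|F_s|\le E^2$, $|F_t|\le2E^2$. When the first moment is finite, $F$ differs by a constant from $\int(x_\theta-s)_+|u(t)|^2dx$.

Let $\Omega=[0,\infty)\times[0,\infty)$ if $V\not\equiv0$ and $\Omega=[0,\infty)\times\R$ if $V\equiv0$. The following estimate is the core of the paper.

\begin{proposition}\label{prop:convex}
There are $\alpha=\alpha(d,p,q,\eta)\in(0,1)$ and $C$ such that, for all $z_0=(t_0,s_0)$ and $z_1=(t_1,s_1)$ in $\Omega$ and all $\lambda\in[0,1]$,
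\[
F\big((1-\lambda)z_0+\lambda z_1\big)\le(1-\lambda)F(z_0)+\lambda F(z_1)+C|t_1-t_0|^{1-\alpha}.
\]
\end{proposition}

\section{Proof that Prop. \ref{prop:convex} implies Theor. \ref{th:vel}}\label{sec:vel}

\begin{lemma}\label{lem:slope}
Let $e=(\pm1,c)$ with $c\in\R$, let $1\le h\le H$, and suppose $z,z+He\in\Omega$. Then
\[
\frac{F(z+he)-F(z)}h\le\frac{F(z+He)-F(z)}H+Ch^{-\alpha}.
\]
\end{lemma}
\proof For $H\le2h$ apply Proposition \ref{prop:convex} with $\lambda=h/H$. In general pass from $h$ to $H$ through $2h,4h,\dots$, and add up the errors, which form a geometric series. \qed

\medskip
Let $(1,c)\in\Omega$. By Lemma \ref{lem:slope} with $z=0$, the bounded function $F(t,ct)/t$ satisfies
\[
\frac{F(t,ct)}t\le\liminf_{H\to\infty}\frac{F(H,cH)}H+Ct^{-\alpha}.
\]
Hence it has a limit $\Phi^\theta(c)$. The functions $c\mapsto F(t,ct)/t$ are convex, with derivative $-\mu_t(\{\theta\cdot y>c\})$. So these derivatives converge to $(\Phi^\theta)'(c)$ for almost every $c$.

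Let $\mu$ be a limit point of the tight family $\mu_t$ as $t\to+\infty$. Its mass is $\|u_0\|_{L^2}^2$, and
\[
\mu(\{\theta\cdot y>c\})=-(\Phi^\theta)'(c)\quad\text{for all $\theta$ and almost all $c>0$.}
\]
Used for $\theta$ and $-\theta$, this determines the image of $\mu$ under $y\mapsto\theta\cdot y$ away from $0$. The total mass determines it at $0$. Thus the Fourier transform of $\mu$ is determined on every line through the origin. There is therefore only one limit point, and Theorem \ref{th:vel} is proved. \qed

\medskip
We record two formulas for later use. By \eqref{eq:F} we have $F(0,ct)=o(t)$ for $c>0$, and by \eqref{eq:F} and \eqref{eq:tight} we have $|F(t,ct)-F(0,ct)|\lesssim t(c^{-1}+o(1))$. So $\Phi^\theta(c)\to0$ as $c\to+\infty$. Integrating $(\Phi^\theta)'$ and using that $F$ is Lipschitz, we find that for $(1,c)\in\Omega$
\begin{equation}\label{eq:Phi}
\frac{F(t,s)}t\to\Phi^\theta(c)=\int(\theta\cdot y-c)_+\,d\mu_+(y)\quad\text{as }t\to+\infty,\ \frac st\to c .
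\end{equation}
If $V\equiv0$, the momentum is conserved and $F^\theta(t,0)-F^{-\theta}(t,0)=2t\int\Im(\bar u_0\partial_\theta u_0)$. Then \eqref{eq:Phi} gives
\begin{equation}\label{eq:bar}
\int y\,d\mu_+(y)=2\int\Im(\bar u_0\nabla u_0)\,dx .
\end{equation}

\section{Proof of Proposition \ref{prop:convex}}\label{sec:convex}

\subsection{The stress at low density}

Let $K(s)=(\pi\cosh s)^{-1}$, so that $\int K=1$ and $|K''|\le K$. For $\ell\ge1$ set $K_\ell(s)=\ell^{-1}K(s/\ell)$ and $k_\ell(s)=\int_{-\infty}^sK_\ell$. For $w\in H^1$ and $c\in\R$ define
\begin{align*}
\rho_\ell[w](s)&=\int K_\ell(x_\theta-s)|w|^2dx,\\
\T_{\ell,c}[w](s)&=\int K_\ell(x_\theta-s)\big(|2\partial_\theta w-\im cw|^2+2P(|w|^2)\big)dx-\int K_\ell''(x_\theta-s)|w|^2dx .
\end{align*}
Let $F_\ell$ be the convolution of $F$ with $K_\ell$ in the variable $s$. Then $|F_\ell-F|\lesssim\ell$ and $\partial_tF_\ell=2\int k_\ell(x_\theta-s)\Im(\bar u\partial_\theta u)$. By \eqref{eq:F} and \eqref{eq:mom}, $F_\ell$ is $C^2$ and
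\begin{equation}\label{eq:hess}
\partial_s^2F_\ell=\rho_\ell[u(t)],\qquad(\partial_t+c\partial_s)^2F_\ell=\T_{\ell,c}[u(t)]-2\int k_\ell(x_\theta-s)\partial_\theta V|u|^2dx .
\end{equation}
Splitting the last integral at $x_\theta=s/2$, we have for $s\ge0$
\begin{equation}\label{eq:force}
\Big|\int k_\ell(x_\theta-s)\partial_\theta V|u|^2dx\Big|\lesssim\langle s\rangle^{-1-\eta}+e^{-s/(2\ell)}=:R_\ell(s).
\end{equation}

\begin{lemma}\label{lem:low}
There is $\gamma=\gamma(d,p,q)\in(0,1/2]$ such that, for $\|w\|_{H^1}\le2E$, $1\le\ell\le L$ and all $c\in\R$,
\[
\int_{\{s\,:\,\rho_\ell[w](s)\le2/L\}}\big(\T_{\ell,c}[w](s)\big)_-\,ds\lesssim\ell^{-2}+(\ell/L)^\gamma .
\]
\end{lemma}
\proof The term containing $c$ is nonnegative. The term with $K_\ell''$ contributes at most $\ell^{-2}\|w\|_{L^2}^2$. It remains to treat the pressure.

Tile $\R^d$ by unit cubes $Q$ with centers $x_Q$. Let $r\in\{p,q\}$. Since $r$ is energy subcritical, the Gagliardo--Nirenberg inequality gives, for all small $\gamma>0$,
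\[
\int_Q|w|^{r+1}\lesssim\|w\|_{L^2(Q)}^{2\gamma}\|w\|_{H^1(Q)}^{r+1-2\gamma}\lesssim\|w\|_{L^2(Q)}^{2\gamma}\|w\|_{H^1(Q)}^2 .
\]
In the second inequality we used $2\gamma\le p-1$ and $\|w\|_{H^1}\le2E$.

On $Q$ the function $K((x_\theta-s)/\ell)$ is comparable to $\kappa_Q(s):=K((\theta\cdot x_Q-s)/\ell)$. If $\rho_\ell[w](s)\le2/L$, then $\kappa_Q(s)\|w\|^2_{L^2(Q)}\lesssim\ell/L$ for every $Q$. For such $s$, by \eqref{eq:P},
\[
\int K_\ell(x_\theta-s)|P(|w|^2)|dx\lesssim(\ell/L)^\gamma\sum_Q\ell^{-1}\kappa_Q(s)^{1-\gamma}\|w\|^2_{H^1(Q)} .
\]
We conclude by integrating in $s$, because $\int\ell^{-1}\kappa_Q^{1-\gamma}ds\lesssim1$. \qed

\subsection{The sup-convolution}

From now on $\alpha=\min(\gamma/8,\eta/4)$. The next lemma allows for error terms, which will be needed in Sect. \ref{sec:prof}.

\begin{lemma}\label{lem:sup}
Given $C_0$, there are $h_0$ and $C$ with the following property. Let $h\ge h_0$, $\ell=h^{1/4}$, $L=h^{1/2}$, $c\in\R$, and let $G\in C^2([0,h]\times\R)$ satisfy $|G_s|\le2E^2$. Suppose that for each $t\in[0,h]$ there is $w(t)$ with $\|w(t)\|_{H^1}\le2E$ such that
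\begin{align}
|G_{ss}(t,s)-\rho_\ell[w(t)](s)|&\le1/L&&\text{for all }s,\label{eq:a}\\
G_{tt}(t,s)&\ge\T_{\ell,c}[w(t)](s)-C_0R_\ell(s)-\epsilon(t)&&\text{for }s\ge0,\label{eq:b}
\end{align}
where $\epsilon\ge0$ and $\int_0^h\epsilon\le1/h$. Then for $\lambda\in[0,1]$
\[
G(\lambda h,0)\le(1-\lambda)G(0,0)+\lambda G(h,0)+Ch^{1-\alpha}.
\]
\end{lemma}
\proof Set $M=2E^2$ and $b=h^{1-\alpha}$, and take $h_0$ so large that $ML\le b/2$. For $s\in[b,2b]$ define
\[
\widetilde G(t,s)=\max_{\sigma\in\R}\Big(G(t,\sigma)-\frac{(\sigma-s)^2}{2L}\Big).
\]
We have $0\le\widetilde G-G\le M^2L/2$, and therefore
\begin{equation}\label{eq:close}
|\widetilde G(t,s)-G(t,0)|\lesssim b\quad\text{for }s\in[b,2b].
\end{equation}

At a maximizer $\sigma$ we have
\[
s=\Lambda_t(\sigma):=\sigma-LG_s(t,\sigma),\qquad G_{ss}(t,\sigma)\le1/L .
\]
In particular $|\sigma-s|\le ML$, so $\sigma$ belongs to
\[
\Gamma_t:=\{\sigma\in[b/2,3b]\,:\,G_{ss}(t,\sigma)\le1/L\}.
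\]
By \eqref{eq:a}, on $\Gamma_t$ we have $\rho_\ell[w(t)]\le2/L$ and $0\le\Lambda_t'\le2$. Then \eqref{eq:b} and Lemma \ref{lem:low} give
\begin{equation}\label{eq:Gam}
\begin{aligned}
\int_{\Gamma_t}(G_{tt})_-\,d\sigma&\lesssim\ell^{-2}+(\ell/L)^\gamma+b^{-\eta}+be^{-b/(4\ell)}+b\epsilon(t)\\
&\lesssim h^{-2\alpha}+b\epsilon(t).
\end{aligned}
\end{equation}

Fix $s$. The function $\widetilde G(\cdot,s)$ is a maximum of functions whose second derivatives are uniformly bounded. It is therefore semiconvex. So it has a second order Taylor expansion at almost every $t$, with second derivative $\widetilde G_{tt}(t,s)$, and its distributional second derivative is at least $\widetilde G_{tt}\,dt$. Let $t\in(0,h)$ be such a point and let $\sigma$ be a maximizer there. Then $\widetilde G(\cdot,s)-G(\cdot,\sigma)$ has a minimum at $t$, so that $\widetilde G_{tt}(t,s)\ge G_{tt}(t,\sigma)$. Hence
\[
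(\widetilde G_{tt}(t,s))_-\le\sum_{\sigma\in\Gamma_t,\ \Lambda_t(\sigma)=s}(G_{tt}(t,\sigma))_- .
\]
By Fubini's theorem, the area formula for $\Lambda_t$, and \eqref{eq:Gam},
\[
\int_b^{2b}\!\!\int_0^h(\widetilde G_{tt})_-\,dt\,ds\le2\int_0^h\!\!\int_{\Gamma_t}(G_{tt})_-\,d\sigma\,dt\lesssim h^{1-2\alpha}+b/h\lesssim bh^{-\alpha}.
\]
So there is $s\in[b,2b]$ with $\int_0^h(\widetilde G_{tt}(t,s))_-dt\lesssim h^{-\alpha}$. For this $s$,
\[
\widetilde G(\lambda h,s)\le(1-\lambda)\widetilde G(0,s)+\lambda\widetilde G(h,s)+Ch^{1-\alpha}.
\]
Together with \eqref{eq:close}, this proves the lemma. \qed

\medskip
We can now prove Proposition \ref{prop:convex}. We may assume $h:=t_1-t_0\ge0$. For $h\le h_0$ the claim follows from the convexity of $F(t_0,\cdot)$ and from $|F_t|\le2E^2$. For $h>h_0$ set $c=(s_1-s_0)/h$, $\ell=h^{1/4}$ and
\[
G(t,s)=F_\ell(t_0+t,s_0+ct+s),\qquad w(t)=u\big(t_0+t,\cdot+(s_0+ct)\theta\big).
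\]
If $V\not\equiv0$, then $s_0+ct\ge0$ on $[0,h]$, and $R_\ell$ is decreasing on $[0,\infty)$. If $V\equiv0$, the last term in \eqref{eq:hess} is absent. In both cases \eqref{eq:hess}--\eqref{eq:force} give \eqref{eq:a}--\eqref{eq:b} with $\epsilon=0$. Since $|F-F_\ell|\lesssim h^{1/4}$, Lemma \ref{lem:sup} yields the claim. \qed

\section{Dispersion away from the rays}\label{sec:disp}

In this section and the next we assume (H4), and implicit constants may depend on $u$ and on the sets considered. Put $2^*=\frac{2d}{d-2}$ and $2_*=\frac{2d}{d+2}$. We use the Strichartz estimate of \cite{KT}: if $(\im\partial_t+\Delta)w=f_1+f_2$ on an interval containing $t_0$, then
\begin{equation}\label{eq:str}
\|w\|_{L^\infty L^2\cap L^2L^{2^*}}\le C_d\big(\|w(t_0)\|_{L^2}+\|f_1\|_{L^1L^2}+\|f_2\|_{L^2L^{2_*}}\big).
\end{equation}
Let $W=\beta(|u|^2)$ and $\NN=(V+W)u$. By (H2) and Sobolev embedding, $\NN(t)$ is bounded in $L^2+L^{2_*}$.

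Let $\varepsilon_0>0$ be a small constant depending only on $d$. Both $d(p-1)/2$ and $d(q-1)/2$ lie in $[2,2^*)$. By H\"older's inequality there is $m_*=m_*(d,\beta,E)>0$ such that, for every measurable $A$,
\[
\|u(t)\|^2_{L^2(A)}\le m_*\quad\Longrightarrow\quad\|W(t)\|_{L^{d/2}(A)}\le\varepsilon_0 .
\]
Let $\A$ be the finite set of points $y$ with $\mu_+(\{y\})\ge m_*$, to which we add $0$ if $V\not\equiv0$. We call a closed set $A$ \emph{light} if $A\cap\A=\emptyset$ and $\mu_+(A)<m_*$. Every $y\notin\A$ is the center of a light ball, and $\{|y|\ge R\}$ is light for $R$ large. If $A$ is light, Theorem \ref{th:vel} provides $T_0\ge1$ such that
\begin{equation}\label{eq:light}
\|W(t)\|_{L^{d/2}(tA)}\le\varepsilon_0,\qquad\|V\|_{L^\infty(tA)}\lesssim t^{-1-\eta}\qquad\text{for }t\ge T_0 .
\end{equation}
This is the only place where the proof uses the existence of $\mu_+$ to control the nonlinearity.

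Finally we set $D=2\nabla-\im x/t$ and note that, with $\chi$ and its derivatives evaluated at $x/t$,
\begin{equation}\label{eq:comm}
(\im\partial_t+\Delta)(\chi w)=\chi(\im\partial_t+\Delta)w+t^{-1}\nabla\chi\cdot Dw+t^{-2}(\Delta\chi)w .
\end{equation}

\subsection{A propagation estimate}

\begin{lemma}\label{lem:press}
If $A$ is closed and disjoint from $\A$, then
\[
\int_1^\infty\frac{dt}t\int_{tA}|P(|u|^2)|dx<\infty .
\]
\end{lemma}
\proof Let $\chi$ be smooth and supported in a light set, with $\nabla\chi$ compactly supported, and let $w=\chi(x/t)u$. On $[T,2T]$ the last two terms of \eqref{eq:comm}, applied to $u$, are $O(1)$ in $L^1L^2$. By \eqref{eq:str} and \eqref{eq:light}, for $T$ large,
\[
\|w\|_{L^2([T,2T],L^{2^*})}\le C+C_d\varepsilon_0\|w\|_{L^2([T,2T],L^{2^*})}.
\]
This norm is finite, hence bounded uniformly in $T$. For $r\in\{p,q\}$ we have $d(r-1)/2\ge2$, so interpolation with the mass gives
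\[
\|w\|_{L^{r+1}}^{r+1}\lesssim\|w\|_{L^{2^*}}^{d(r-1)/2}\lesssim\|w\|_{L^{2^*}}^2 .
\]
Thus $\int_T^{2T}\frac{dt}t\int|w|^{r+1}dx\lesssim1/T$. We sum over dyadic $T$ and cover $A$ by finitely many sets of the form $\{\chi=1\}$. \qed

\begin{lemma}\label{lem:mor}
If $A$ is compact and disjoint from $\A$, then
\[
\int_1^\infty\frac{dt}t\int_{tA}|Du|^2dx<\infty .
\]
\end{lemma}
\proof For $v\in\A$ let $l_v$ be the affine function tangent to $\langle y\rangle$ at $v$. As $\tau\searrow0$, the compact neighborhoods $\{l_v+\tau\ge\langle y\rangle\}$ of $v$ shrink to $v$. Fix $\tau$ so that they are disjoint from each other and from $A$. Let $g$ be a mollification, at a sufficiently small scale, of
\[
\max\Big(\langle y\rangle,\ \max_{v\in\A}l_v+\tau\Big).
\]
Then $g$ is smooth and convex. It is affine near each point of $\A$, and constant near $0$ if $V\not\equiv0$. Its Hessian is positive definite on $A$. At infinity it is a mollification of $\langle y\rangle$, so $\nabla g$ and $g-y\cdot\nabla g$ are bounded, and the derivatives of order $j\ge2$ are $O(\langle y\rangle^{1-j})$.

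We apply \eqref{eq:mom} with $a=tg(x/t)$, $t\ge1$. The quantity $M_a$ is bounded and, with the derivatives of $g$ evaluated at $x/t$,
\[
\dot M_a=\int\Big[\frac1t\Re\nabla^2g(Du,\overline{Du})+\frac2t\Delta g\,P(|u|^2)-\frac{\Delta^2g}{t^3}|u|^2-2\nabla g\cdot\nabla V|u|^2\Big]dx .
\]
The second term is integrable in time by Lemma \ref{lem:press}. The third is $O(t^{-3})$ and the fourth is $O(t^{-1-\eta})$. So the first term, which is nonnegative, is integrable. \qed

\subsection{The global Strichartz estimate}

Fix a light ball $B_0$, with $T_0$ as in \eqref{eq:light}. Call a ball $B=\{|y-y_0|\le r\}$ \emph{admissible} if $r\le1$ and the concentric ball of radius $8r$ lies in $B_0$. For such a ball set
\[
B^\lambda(t)=\{x:|x-ty_0|\le\lambda rt\},\qquad\chi=\chi_0\Big(\frac{x/t-y_0}r\Big),\qquad\Theta=\Theta_0\Big(\frac{-2\im\nabla-y_0}r\Big).
\]
Here $\Theta_0\in C_c^\infty(\{|y|<4\})$ is fixed and equal to $1$ for $|y|\le3$. The norm of $\Theta$ on the Lebesgue spaces is bounded by a constant depending only on $d$. Below, $k$ is a large exponent depending only on $d$, and no implicit constant depends on $B$. Set
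\[
\omega(t)=\|Du(t)\|_{L^2(tB_0)}+t^{-1},
\]
so that $\int_1^\infty\omega^2dt/t<\infty$ by Lemma \ref{lem:mor}.

\begin{lemma}\label{lem:micro}
For $s\ge t\ge1$ and $f$ supported outside $B^5(s)$,
\begin{equation}\label{eq:ns}
\|\Theta e^{\im(t-s)\Delta}f\|_{(L^2\cap L^{2^*})(B^2(t))}\lesssim r^{-k}s^{-3}\|\langle x/s\rangle^{-1}f\|_{L^2+L^{2_*}}.
\end{equation}
Moreover, for $z:=\chi(1-\Theta)u$,
\begin{equation}\label{eq:ell}
\|D(1-\Theta)u(t)\|_{L^2(B^2(t))}+\|z(t)\|_{L^2}\lesssim r^{-k}\omega(t).
\end{equation}
\end{lemma}
\proof The kernel of $\Theta e^{\im(t-s)\Delta}$ is an integral over $|2\xi-y_0|\le4r$ with phase $(x-x')\cdot\xi+(s-t)|\xi|^2$. For $x\in B^2(t)$ we have $|x+2(s-t)\xi-sy_0|\le4rs$. So for $x'\notin B^5(s)$ the gradient of the phase has size at least $|x'-sy_0|/5\ge rs$, while its Hessian is $O(s)$. Integrating by parts $m$ times, we bound the kernel by $C_mr^d(r|x'-sy_0|)^{-m}$. For $m$ large this gives \eqref{eq:ns}.

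Next, $D(1-\Theta)u=(1-\Theta)Du-[D,\Theta]u$, and $[D,\Theta]$ has norm $O(1/(rt))$ on $L^2$. We split $Du$ into its parts inside and outside $B^5(t)$ and apply \eqref{eq:ns} with $s=t$ to the second. This bounds the first term of \eqref{eq:ell}, and hence also $\|Dz\|_{L^2}$.

Finally, $z=(1-\Theta)\chi u+O(r^{-3}t^{-1})$ in $H^1$. The Fourier transform of $(1-\Theta)\chi u$ is supported in $|2\xi-y_0|\ge3r$, and $z$ is supported in $B^2(t)$. Therefore
\[
3r\|z\|_{L^2}\le\|(2\nabla-\im y_0)z\|_{L^2}+Cr^{-3}t^{-1}\le\|Dz\|_{L^2}+2r\|z\|_{L^2}+Cr^{-3}t^{-1}.
\]
This completes the proof of \eqref{eq:ell}. \qed

\begin{lemma}\label{lem:glob}
For every admissible $B$ we have $\int_{T_0}^\infty\|u(t)\|^2_{L^{2^*}(B^5(t))}dt<\infty$.
\end{lemma}
\proof Let $T=2^JT_0$ with $J\in\mathbb N$, and set
\[
Z_\lambda(B)^2=\int_{T_0}^T\|u(t)\|^2_{L^{2^*}(B^\lambda(t))}dt .
\]
We estimate separately the two terms of $\chi u=\chi\Theta u+z$. In this proof $C_d$ denotes constants depending only on $d$.

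For the first term we solve the equation backward from time $T$:
\begin{equation}\label{eq:duh}
\chi\Theta u(t)=\chi\Theta e^{\im(t-T)\Delta}u(T)+\im\int_t^T\chi\Theta e^{\im(t-s)\Delta}\NN(s)\,ds .
\end{equation}
By \eqref{eq:ns}, the part of $\NN(s)$ outside $B^5(s)$ contributes $O(r^{-k}t^{-2})$ in $L^2\cap L^{2^*}$. Inside $B^5(s)$ we use \eqref{eq:light}: the term $Vu$ is $O(1)$ in $L^1L^2$, and $Wu$ has norm at most $\varepsilon_0Z_5(B)$ in $L^2L^{2_*}$. By \eqref{eq:str},
\begin{equation}\label{eq:one}
\|\chi\Theta u\|_{L^2([T_0,T],L^{2^*})}\le Cr^{-k}+C_d\varepsilon_0Z_5(B).
\end{equation}

For the second term we work on each dyadic interval $I=[T_I,2T_I]\subset[T_0,T]$. Let $\omega_I^2=\int_I\omega^2dt/t$. By \eqref{eq:ell} there is $t_I\in I$ with $\|z(t_I)\|_{L^2}\lesssim r^{-k}\omega_I$. We apply \eqref{eq:comm} to $(1-\Theta)u$. By \eqref{eq:ell}, and after increasing $k$, the last two terms are $O(r^{-k}\omega_I)$ in $L^1(I,L^2)$. The first is
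\[
\chi(1-\Theta)\NN=\chi(1-\Theta)\mathbf 1_{B^5(t)}\NN-\chi\Theta\mathbf 1_{\R^d\setminus B^5(t)}\NN ,
\]
which we bound by \eqref{eq:light} and \eqref{eq:ns}. Then \eqref{eq:str}, with initial time $t_I$, gives
\begin{equation}\label{eq:two}
\|z\|_{L^\infty(I,L^2)\cap L^2(I,L^{2^*})}\le Cr^{-k}(\omega_I+T_I^{-\eta})+C_d\varepsilon_0\Big(\int_I\|u\|^2_{L^{2^*}(B^5(t))}dt\Big)^{1/2}.
\end{equation}
We square, sum over $I$ and add \eqref{eq:one}. The result is
\[
Z_1(B)\le C_1r^{-k}+C_d\varepsilon_0Z_5(B),
\]
with $C_1$ independent of $B$ and $T$.

Let $S$ be the supremum of $r^kZ_1(B)$ over all admissible balls. It is finite, since $T<\infty$ and $H^1\subset L^{2^*}$. The ball of center $y_0$ and radius $5r$ can be covered by a number, depending only on $d$, of balls of radius $r/4$ centered in it. These balls are admissible. Hence $Z_5(B)\le C_d4^kr^{-k}S$, and
\[
S\le C_1+C_d4^k\varepsilon_0S .
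\]
We fix $\varepsilon_0$ so that the last coefficient is at most $1/2$. Then $S\le2C_1$, and the lemma follows on letting $T\to\infty$. \qed

\section{End of the proof of Theorem \ref{th:scatt}}\label{sec:end}

Let $h_+$ be a weak limit in $H^1$ of $e^{-\im T\Delta}u(T)$ along some sequence $T\to+\infty$, and let $B$ be an admissible ball. By \eqref{eq:two} and Lemma \ref{lem:glob},
\[
\|\chi(1-\Theta)u(t)\|_{L^2}\to0 .
\]
Estimating \eqref{eq:duh} in $L^2$ in the same way as before, we get for all $T\ge t\ge T_0$
\[
\big\|\chi\Theta\big(u(t)-e^{\im(t-T)\Delta}u(T)\big)\big\|_{L^2}\lesssim r^{-k}t^{-\eta}+\Big(\int_t^\infty\|u(s)\|^2_{L^{2^*}(B^5(s))}ds\Big)^{1/2}.
\]
By weak lower semicontinuity we can replace $e^{-\im T\Delta}u(T)$ by $h_+$. The right hand side tends to $0$ as $t\to+\infty$.

Recall that for $h\in L^2$
\begin{equation}\label{eq:free}
e^{\im t\Delta}h=(2\im t)^{-d/2}e^{\im|x|^2/(4t)}\,\widehat h(x/(2t))+o(1)\quad\text{in }L^2 .
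\end{equation}
Applied to $(1-\Theta)h_+$, this gives $\chi(1-\Theta)e^{\im t\Delta}h_+\to0$ in $L^2$. Adding up, we find $\|u(t)-e^{\im t\Delta}h_+\|_{L^2(tB)}\to0$.

Every point outside $\A$ is the center of a ball which is admissible for some light $B_0$. By compactness and \eqref{eq:tight} it follows that, for every $\delta>0$,
\begin{equation}\label{eq:out}
\lim_{t\to+\infty}\int_{{\rm dist}(x/t,\A)\ge\delta}|u(t)-e^{\im t\Delta}h_+|^2dx=0 .
\end{equation}
By \eqref{eq:free} and \eqref{eq:out}, $\mu_+$ coincides with $2^{-d}|\widehat h_+(y/2)|^2dy$ outside $\A$. Let $v_1,\dots,v_N$ be the points of $\A$ with $m_j:=\mu_+(\{v_j\})>0$. This gives \eqref{eq:mu} and the lower bound on the $m_j$.

By a diagonal argument we choose $\delta(t)\to0$, with $t\delta(t)\to\infty$, so slowly that two things hold. First, \eqref{eq:out} remains true with $\delta=\delta(t)$. Second, for each $v\in\A$, the $\mu_t$-masses of the balls of center $v$ and radii $\delta(t)$ and $2\delta(t)$ both tend to $\mu_+(\{v\})$. By \eqref{eq:free}, the mass of $e^{\im t\Delta}h_+$ in the region ${\rm dist}(x/t,\A)\le2\delta(t)$ tends to $0$. Thus $\|u_j(t)\|_{L^2}^2\to m_j$ and \eqref{eq:dec} holds for $\sigma=0$. All the terms in \eqref{eq:dec} are bounded in $H^1$, so interpolation gives $0<\sigma<1$. \qed

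\section{Proof of Theorem \ref{th:prof}}\label{sec:prof}

\subsection{The limit solution}

The functions $u_n(t,x)=u(t_n+t,x_n+x)$ are bounded in $L^\infty H^1$, and $\partial_tu_n$ is bounded in $L^\infty H^{-1}$. Along a subsequence they converge weakly in $H^1$ for each $t\in\R$. They also converge strongly in $L^2_{loc}\cap L^{q+1}_{loc}$, locally uniformly in $t$. The limit solves the equation in the statement, so by uniqueness it is $U$. In particular $U$ is global and $\|U(t)\|_{H^1}\le E$.

For each $\varepsilon>0$ and all large $n$, the measure $\mu_{t_n}$ gives mass at least $\|U_0\|^2_{L^2}-\varepsilon$ to a ball of center $x_n/t_n$ and radius $o(1)$. By tightness $x_n/t_n$ is bounded. Passing to a subsequence, we can assume $x_n/t_n\to v$, and then $\mu_+(\{v\})\ge\|U_0\|_{L^2}^2$. We will show that $U$ is non-radiating with velocity $v$. Since $U$ then determines $v$, the whole sequence $x_n/t_n$ converges.

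Theorem \ref{th:vel} applies to $U$ and to $\overline{U(-t)}$. So the distribution of $x/t$ for $U$ has limits $\nu_\pm$ as $t\to\pm\infty$.

If $x_n\equiv0$, let $\theta$ be any unit vector. If $|x_n|\to\infty$, we can assume $x_n/|x_n|\to\theta_0$, and we take any unit $\theta$ with $\theta\cdot\theta_0>0$. Set $c=\theta\cdot v\ge0$. In both cases, for $n$ large,
\begin{equation}\label{eq:line}
\theta\cdot x_n+ct\ge0\quad\text{for }|t|\le t_n/2 .
\end{equation}
Let $F_U$ be the mass potential of $U$ in the direction $\theta$. Up to a constant, that of $u_n$ is $F_n(t,s)=F(t_n+t,\theta\cdot x_n+s)$. For a function $G(t,s)$ we write
\[
\delta_hG=G(h,ch)+G(-h,-ch)-2G(0,0).
\]

\subsection{Second differences}

We apply Lemma \ref{lem:slope} in the two directions $\pm(1,c)$, with $H=t_n/2$. This is allowed by \eqref{eq:line}, and gives $\delta_hF_n/h\le\delta_HF_n/H+Ch^{-\alpha}$. By \eqref{eq:Phi},
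\[
\delta_HF_n=\big(\tfrac32+\tfrac12-2\big)\Phi^\theta(c)\,t_n+o(t_n)=o(t_n).
\]
Hence, for every fixed $h\ge1$,
\begin{equation}\label{eq:up}
\limsup_{n\to\infty}\delta_hF_n\le Ch^{1-\alpha}.
\end{equation}

Next we show that the rest of the solution cannot compensate for the contribution of $U$. Fix $h\ge h_0$, and let $\ell=(2h)^{1/4}$ and $w_n=u_n-U$. We claim that
\begin{gather}
\sup_{|t|\le h}\ \sup_s\big|\rho_\ell[u_n]-\rho_\ell[U]-\rho_\ell[w_n]\big|\to0,\label{eq:BL1}\\
\int_{-h}^h\sup_s\big|\T_{\ell,c}[u_n]-\T_{\ell,c}[U]-\T_{\ell,c}[w_n]\big|\,dt\to0 .\label{eq:BL2}
\end{gather}
Indeed, $U\bar w_n\to0$ in $L^1$ uniformly for $|t|\le h$. This gives \eqref{eq:BL1} and takes care of the terms with $K''_\ell$ in \eqref{eq:BL2}. Now fix $t$. By \eqref{eq:P},
\[
\big|P(|u_n|^2)-P(|U|^2)-P(|w_n|^2)\big|\lesssim\sum_{r\in\{p,q\}}\big(|U||w_n|^r+|U|^r|w_n|\big),
\]
and the right hand side tends to $0$ in $L^1$. The functions $K_\ell(x_\theta-s)(2\partial_\theta U-\im cU)$, for $s\in\R$, form a relatively compact subset of $L^2$. Since $w_n\rightharpoonup0$ in $H^1$, the kinetic cross term tends to $0$ uniformly in $s$. Dominated convergence in $t$ then gives \eqref{eq:BL2}.

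Consider, on $[0,2h]\times\R$,
\[
G(t,s)=(F_n-F_U)_\ell\big(t-h,c(t-h)+s\big),\qquad w(t)=w_n\big(t-h,\cdot+c(t-h)\theta\big).
\]
We use \eqref{eq:hess} for both $u$ and $U$. The force term of $u$ is controlled by \eqref{eq:force} and \eqref{eq:line}. The force term of $U$ is absent if $|x_n|\to\infty$, and is controlled by \eqref{eq:force} if $x_n\equiv0$, since then $c=0$. By \eqref{eq:BL1}--\eqref{eq:BL2}, the hypotheses of Lemma \ref{lem:sup} hold for $n$ large, with $2h$ in place of $h$. Taking $\lambda=1/2$ we get $\delta_h(F_n-F_U)\ge-Ch^{1-\alpha}$. With \eqref{eq:up}, this yields
\begin{equation}\label{eq:U}
\delta_hF_U\le Ch^{1-\alpha}\quad\text{for all }h\ge h_0 .
\end{equation}

\subsection{Conclusion}

We divide \eqref{eq:U} by $h$ and let $h\to\infty$. By \eqref{eq:Phi}, applied to $U$ and to $\overline{U(-t)}$,
\[
\int(\theta\cdot y-c)_+\,d\nu_++\int(c-\theta\cdot y)_+\,d\nu_-\le0 .
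\]
So $\theta\cdot(y-v)\le0$ on the support of $\nu_+$, and $\theta\cdot(y-v)\ge0$ on the support of $\nu_-$.

If $x_n\equiv0$, this holds for all $\theta$, and both supports reduce to $\{0\}$. If $|x_n|\to\infty$, then $\nu_+$ and $\nu_-$ have the same mass and, by \eqref{eq:bar}, the same barycenter. Both are therefore supported in the hyperplane $\theta\cdot(y-v)=0$. The allowed vectors $\theta$ span $\R^d$, so both supports reduce to $\{v\}$. Thus $U$ is non-radiating with velocity $v$.

It remains to prove \eqref{eq:loc}. Let now $\theta$ be arbitrary, $c=\theta\cdot v$, $s\ge0$ and $g(t)=F_U(t,s+ct)$. Note that $c=0$ if the equation of $U$ contains $V$. By \eqref{eq:Phi}, $g(t)/t\to0$ as $t\to\pm\infty$. Lemma \ref{lem:slope} applies to all time translates of $U$. Letting $H\to\infty$ in it, we get $g(t')-g(t)\le C|t'-t|^{1-\alpha}$ whenever $|t'-t|\ge1$. Exchanging $t$ and $t'$,
\[
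|F_U(t,s+ct)-F_U(0,s)|\lesssim|t|^{1-\alpha}\quad\text{for }s\ge0,\ |t|\ge1 .
\]
We use this for $s=R$ and $s=2R$ and subtract. By \eqref{eq:F},
\[
\int_{\theta\cdot(x-vt)>2R}|U(t)|^2dx\le\int_{\theta\cdot x>R}|U_0|^2dx+\frac{C|t|^{1-\alpha}}R .
\]
Taking $R=|t|^{1-\alpha/2}/(2\sqrt d)$, and summing over the $2d$ coordinate directions, we obtain \eqref{eq:loc}. \qed

\medskip
\noindent{\it Proof of Corollary \ref{cor}.} We use the profile decomposition in $H^1$, see \cite{HK}. Along a subsequence it provides centers $x_{k,n}$, with $|x_{k,n}-x_{k',n}|\to\infty$ for $k\ne k'$, and nonzero weak limits $U_k(0)$ of $u(t_n,\cdot+x_{k,n})$. They satisfy the stated convergence in $L^r$, and $\sum_k\|U_k(0)\|^2_{L^2}\le\|u_0\|^2_{L^2}$.

After a further extraction, $|x_{k,n}|\to\infty$ for all $k$ with at most one exception, for which we can take $x_{k,n}\equiv0$. Theorem \ref{th:prof} applies to each profile. Under (H4), we apply Theorem \ref{th:scatt} with $V=0$ to each $U_k$ with $|x_{k,n}|\to\infty$. The limit measure of $U_k$ is a single atom, so $\|U_k(0)\|_{L^2}^2\ge m_*$. This bounds the number of profiles. \qed

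\end{document}
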